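\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hA}{\widehat A}
\newcommand{\hG}{\widehat G}
\newcommand{\cU}{\mathcal U}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}

\title{Profinite completions of virtually special cubulated groups have no new finite subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if a group $G$ acts properly, cocompactly and virtually specially on a CAT(0) cube complex, then every finite subgroup of its profinite completion is conjugate into $G$. This covers all cubulated hyperbolic groups, for which only soluble subgroups had been treated. The result is extended to virtually compact special groups that are hyperbolic relative to virtually abelian subgroups, and is shown to fail for good groups of type $VF$.
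\end{abstract}

\section{Introduction}

We call a group $G$ \emph{virtually special cubulated} if it acts properly and cocompactly on a CAT(0) cube complex $X$, and some subgroup $H$ of finite index acts freely with $H\backslash X$ special in the sense of Haglund and Wise \cite{HW}. If the action is only required of $H$, then $G$ is \emph{virtually compact special}. For hyperbolic groups the two notions coincide, and they hold as soon as $G$ acts properly and cocompactly on some CAT(0) cube complex (\cite[Lemma 7.14]{Wi} and \cite{Ag}). Examples are the finitely presented $C'(1/6)$ groups, the hyperbolic Coxeter groups and the uniform lattices in $PSL_2(\mathbb C)$. Finite extensions of right-angled Artin groups by graph automorphisms give examples that are far from hyperbolic.

A residually finite group $G$ has \emph{no new finite subgroups} if every finite subgroup of its profinite completion $\hG$ is conjugate in $\hG$ to a subgroup of $G$. This is the property that allows the torsion of $G$ to be read from its finite quotients. It can fail badly, since the completion of a torsion free group may contain every finite group \cite{Lu}. The question of which groups have it is posed in the introduction of \cite{BZ}.

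The answer is positive for virtually free groups \cite{ZM} and for residually finite soluble minimax groups \cite{KW}. For virtually compact special groups, Minasyan and Zalesskii \cite{MZ} settled the case of subgroups of prime order. The strongest results so far are those of Boggi and Zalesskii \cite{BZ}. They treat finite $p$-subgroups for all virtually compact special groups, and finite \emph{soluble} subgroups when the group is moreover toral relatively hyperbolic. Insoluble subgroups remained open even for hyperbolic groups, and subgroups of order $6$ were not covered outside the relatively hyperbolic case. Correspondingly, the profinite invariant obtained for Coxeter groups in \cite[Theorem C]{HMV} is the poset of classes of finite $p$-subgroups.

In this paper we remove all restrictions on the finite subgroup, and we need no hyperbolicity.

\begin{thm}\label{main}
Virtually special cubulated groups have no new finite subgroups.
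\end{thm}

Our proof has features in common with the method by which Chagas and Zalesskii \cite{CZ} carried conjugacy separability from a subgroup of finite index up to a Bianchi group. One works with a finite extension of a virtual retract of a right-angled group, and transfers the problem to a centralizer whose closure is its own profinite completion. In \cite{BZ} the problem is transferred to the normalizer of a normal $p$-subgroup, which is why the argument stops at soluble groups. We look for the normalized subgroup in the torsion free part instead. For a right-angled Artin group $A$ we build a finite chain of \emph{abstract} groups between $A$ and $\hA$. At each step a finite subgroup either descends the chain, or normalizes the closure of a parabolic subgroup. In the second case the problem passes to the product of that subgroup with the parabolic subgroup centralizing it.

Dehn filling then gives the conclusion for the relatively hyperbolic groups considered in \cite{BZ}, and so for all lattices in $PSL_2(\mathbb C)$.

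\begin{thm}\label{relhyp}
A virtually compact special group that is hyperbolic relative to virtually abelian subgroups has no new finite subgroups.
\end{thm}

The theorem on $p$-subgroups in \cite{BZ} uses only goodness in the sense of Serre and cohomological finiteness. Our last result shows that these hypotheses do not suffice for general finite subgroups.

\begin{thm}\label{example}
There is a residually finite good group of type $VF$ whose profinite completion has uncountably many conjugacy classes of subgroups isomorphic to the alternating group $\mathrm{Alt}(5)$.
\end{thm}

We do not know whether Theorem \ref{main} holds for every virtually compact special group. Our proof uses the action of the whole group on the cube complex.

\section{General Results}

We identify a residually finite group with its image in its profinite completion, and write $F^x=x^{-1}Fx$. Unless we say otherwise, ``generated'' means generated as an abstract group. A \emph{virtual retract} is a retract of a subgroup of finite index. The completion of a virtual retract embeds in the completion of the ambient group.

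We shall use two theorems of Zalesskii and Melnikov (\cite{ZM}, see also \cite[Section 7.1]{Ri}). Let $R=R_1\amalg_{R_0}R_2$ be an amalgamated free product of profinite groups in which $R_1$ and $R_2$ embed. Then:
\begin{itemize}
\item[(Z1)] every finite subgroup of $R$ is conjugate into $R_1$ or $R_2$;
\item[(Z2)] if $x\in R\setminus R_1$, then $R_1\cap R_1^x$ lies in a conjugate of $R_0$.
\end{itemize}

\begin{lem}\label{retract}
Let $G$ be a virtual retract of a residually finite group $G_2$, and let $F\le\hG$. If $F$ is conjugate in $\hG_2$ into $G_2$, then $F$ is conjugate in $\hG$ into $G$.
\end{lem}

\begin{proof}
Let $\rho:G_1\to G$ be a retraction, with $G_1$ of finite index in $G_2$, and let $F^\gamma\le G_2$. Since $\hG_2=\hG_1G_2$, we may assume that $\gamma\in\hG_1$. Then $F^\gamma\le G_2\cap\hG_1=G_1$, and so $F^{\widehat\rho(\gamma)}\le G$.
\end{proof}

For a finite simplicial graph $\Gamma$, let $A_\Gamma$ be the right-angled Artin group generated by the vertices of $\Gamma$, in which adjacent vertices commute. The next proposition is the canonical completion and retraction of Haglund and Wise \cite[Section 6]{HW}. We give the proof because we need it to be equivariant.

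\begin{pro}\label{embedding}
Let $G$ act properly and cocompactly on a CAT(0) cube complex $X$, preserving an orientation of the edges in which parallel edges agree. Let $H$ be a normal subgroup of finite index that acts freely, with $Y=H\backslash X$ special. Put $Q=G/H$, and let $\Gamma$ be the crossing graph of the hyperplanes of $Y$. Then $G$ embeds in $A_\Gamma\rtimes Q$ as a virtual retract, compatibly with the projections to $Q$.
\end{pro}

\begin{proof}
Label each edge of $X$ by the hyperplane of $Y$ dual to its image. Since $Y$ is special:
\begin{itemize}
\item the two labels of a square are distinct, and are adjacent in $\Gamma$;
\item a vertex has at most one incoming and at most one outgoing edge with a given label;
\item two edges at a vertex with adjacent labels span a square.
\end{itemize}
Thus each vertex of $X$ lies on a unique maximal oriented path with all labels equal to a given $v$. As $Y$ is finite, this path is either bi-infinite or finite, possibly a single vertex. Let $v$ act on $X^0$ by moving each vertex one step along its path, the last vertex of a finite path being sent to the first.

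If $u$ and $v$ are adjacent, the $u$-path and the $v$-path through a vertex span a grid of squares, on which $u$ and $v$ change different coordinates. So we obtain a right action of $A_\Gamma$ on $X^0$. Writing $\bar g$ for the image of $g\in G$ in $Q$, we have
$$g(x\cdot a)=(gx)\cdot\bar g(a).$$

Fix $x_0\in X^0$, and let $\lambda(x)\in A_\Gamma$ be the element read along any edge path from $x_0$ to $x$. Then $x_0\cdot\lambda(x)=x$, and $\iota(g)=(\lambda(gx_0),\bar g)$ defines a homomorphism $G\to A_\Gamma\rtimes Q$.

The group $A_\Gamma\rtimes Q$ acts on the finite set $Y^0$ by $y\cdot(a,q)=q^{-1}(y\cdot a)$. Let $G_1$ be the stabilizer of the image of $x_0$. For $(a,q)\in G_1$ there is $g\in G$ with $\bar g=q$ and $gx_0=x_0\cdot a$, and it is unique because $H$ acts freely. Put $\rho(a,q)=g$. The displayed formula shows that $\rho$ is a homomorphism. Finally $\iota(G)\le G_1$ and $\rho\iota$ is the identity.
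\end{proof}

From now on $\Gamma$ is a finite graph with vertex set $V$, and $A=A_\Gamma$. For $U\subseteq V$ let $A_U=\langle U\rangle$. The retraction $r_U:A\to A_U$ that kills $V\setminus U$ extends to $\hA$, so the closure of $A_U$ is its completion $\hA_U$. We have $r_Ur_W=r_{U\cap W}$, and hence $\hA_U\cap\hA_W=\hA_{U\cap W}$.

Let $\lk U$ be the set of vertices adjacent to every vertex of $U$, and let $\st U=U\cup\lk U$. Then $\hA_{\st U}=\hA_U\times\hA_{\lk U}$. A nonempty set $U$ is \emph{irreducible} if the subgraph it spans is not a join of two nonempty subgraphs. Every subset of $V$ is the join of its irreducible factors.

For $\Lambda\le\hA$ put $\Lambda_U=\Lambda\cap\hA_U$. The following lemma is in the spirit of Minasyan's use of commuting retractions \cite{Mi}.

\begin{lem}\label{helly}
\begin{itemize}
\item[(i)] Let $\Lambda\le\hA$ be mapped into itself by all the $r_U$. If finitely many cosets $g_j\Lambda_{W_j}$, with $g_j\in\Lambda$, intersect pairwise, then they have a common element.
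\item[(ii)] For $P,L,L',R\subseteq V$ we have $\hA_P\hA_L\hA_R\cap\hA_P\hA_{L'}\hA_R=\hA_P\hA_{L\cap L'}\hA_R$.
\end{itemize}
\end{lem}

\begin{proof}
(i) A nonempty intersection of two such cosets is again such a coset, so by induction it suffices to consider three of them, $C_1,C_2,C_3$. Translating, we may assume that $1\in C_1\cap C_2$. Choose $a\in C_1\cap C_3$ and $b\in C_2\cap C_3$. Then $c=r_{W_2}(a)$ lies in $C_1\cap C_2$. Also $c^{-1}b=r_{W_2}(a^{-1}b)\in\Lambda_{W_3}$, so $c\in C_3$.

(ii) If $l\in\hA_L$ and $l'\in\hA_{L'}$ satisfy $l\in\hA_Pl'\hA_R$, then applying $r_L$ gives $l\in\hA_P\,r_L(l')\,\hA_R$, and $r_L(l')\in\hA_{L\cap L'}$.
\end{proof}

The next lemma controls cancellation in $\hA$. Its proof is a form of the wall projection used by Haglund and Wise; compare also Shepherd's work on product separability \cite{Sh}.

\begin{lem}\label{cancel}
Suppose that $w_1g_1w_2g_2\cdots w_ng_n=1$, where $g_t\in A$ and $w_t\in\hA_{W_t}$. Put $U=W_1$, and suppose that $w_1$ is not in the subgroup generated by $A_U$ and the groups $\hA_{U'}$ with $U'\subsetneq U$. Then there is $t>1$ such that
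$$U\subseteq W_t\qquad\text{and}\qquad g_1w_2\cdots w_{t-1}g_{t-1}\in\hA_{\st U}\hA_{W_t}.$$
\end{lem}

\begin{proof}
For $t>1$ put $x_t=w_1g_1\cdots w_{t-1}g_{t-1}$ and
$$U_t=\{u\in U\cap W_t\mid x_t\in\hA_U\hA_{\lk u}\hA_{W_t}\}.$$
These triple products are closed. So there is an open normal subgroup $N$ of $\hA$ such that $x_t\notin\hA_U\hA_{\lk u}\hA_{W_t}N$ whenever $t>1$ and $u\in(U\cap W_t)\setminus U_t$. Let $Q=\hA/N$.

For $q\in Q$ and $v\in V$, put $f(q,v)=v$ if $v\in U$ and $q$ lies in the image of $\hA_U\hA_{\lk v}$. Put $f(q,v)=1$ otherwise. If $v$ and $w$ are adjacent, then $f(qw,v)=f(q,v)$, and $f(q,v)$ commutes with $f(q,w)$. Hence $v\mapsto(f(\cdot,v),vN)$ defines a homomorphism from $A$ to the profinite group $(\hA_U)^Q\rtimes Q$. Extending it to $\hA$, we get a continuous map $f:Q\times\hA\to\hA_U$ such that
$$f(q,gh)=f(q,g)f(qg,h).$$
It has three properties.
\begin{itemize}
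\item $f(q,g)\in A_U$ for $g\in A$.
\item $f(1,w_1)=w_1$, because $f(q,v)=v$ for all $v\in U$ and all $q$ in the image of $\hA_U$.
\item $f(x_tN,w_t)\in\hA_{U_t}$ for $t>1$. Indeed, if $q$ is in the image of $x_t\hA_{W_t}$ and $v\in W_t$ has $f(q,v)\ne1$, then $v\in U_t$ by the choice of $N$.
\end{itemize}
Applying $f(1,\cdot)$ to the given relation, we see that $w_1$ lies in the subgroup generated by $A_U$ and the $\hA_{U_t}$. Therefore $U_t=U$ for some $t>1$. Then $U\subseteq W_t$, and Lemma \ref{helly}(ii) gives $x_t\in\hA_U\hA_{\lk U}\hA_{W_t}$. It remains to multiply on the left by $w_1^{-1}$.
\end{proof}

Now let a finite group $K$ act on $\Gamma$, not necessarily faithfully. The completion of $A\rtimes K$ is $\hA\rtimes K$. By a \emph{complement} we mean a subgroup $C\le\hA\rtimes K$ that projects isomorphically onto $K$. All conjugates of $C$ have the form $C^x$ with $x\in\hA$. The group $\hA\rtimes K$ acts on $\hA$ by $(a,k)x=a\,k(x)$. For a $K$-invariant subgroup $\Lambda\le\hA$, we have $C^x\le\Lambda\rtimes K$ if and only if $C$ preserves the coset $x\Lambda$.

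\begin{pro}\label{disconnected}
If every $K$-orbit in $V$ spans a disconnected subgraph of $\Gamma$, then every complement is conjugate to $K$.
\end{pro}

\begin{proof}
We use induction on $|V|$, the case $V=\emptyset$ being trivial. Let $O$ be an orbit, let $O_1,\dots,O_r$ be its components, and put $W=V\setminus O$. The stabilizer $K_1$ of $O_1$ is a proper subgroup of $K$. The group $A$ is the fundamental group of a star of groups, with $A_W$ at the centre and on the edges and with the groups $A_{W\cup O_j}$ at the leaves. Since $K$ permutes the leaves transitively,
$$A\rtimes K=(A_W\rtimes K)\ast_{A_W\rtimes K_1}(A_{W\cup O_1}\rtimes K_1).$$
The three subgroups on the right are virtual retracts, so their completions embed in $\hA\rtimes K$, and
\begin{equation}\label{amalgam}
\hA\rtimes K=(\hA_W\rtimes K)\amalg_{\hA_W\rtimes K_1}(\hA_{W\cup O_1}\rtimes K_1).
\end{equation}
By (Z1) a complement is conjugate into one of the factors. The second factor does not project onto $K$, so it is conjugate into the first, and the induction hypothesis applies.
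\end{proof}

\begin{deff}
A \emph{family} is a $K$-invariant set $\cU$ of irreducible proper subsets of $V$ that contains all irreducible subsets of its members. We denote by $D(\cU)$ the abstract subgroup of $\hA$ generated by $A$ and the groups $\hA_U$, $U\in\cU$. We denote by $\cU_0$ the family of all irreducible proper subsets of $V$.
\end{deff}

Thus $D(\emptyset)=A$. The group $D(\cU)$ is $K$-invariant. It contains $\hA_W$ whenever all irreducible factors of $W$ belong to $\cU$, and so it is mapped into itself by every $r_W$.

\begin{pro}\label{top}
Every complement $C$ is conjugate into $D(\cU_0)\rtimes K$.
\end{pro}

\begin{proof}
Let $v\in V$ and $x\in\hA$, and let $N$ be a closed normal $K$-invariant subgroup of $\hA$. Denote by $C(v,x,N)$ the subgroup of $C$ generated by those $(a,k)\in C$ for which $k(v)$ is equal or adjacent to $v$ and
$$x^{-1}a\,k(x)\in\hA_{\lk v}\,\hA_{\lk k(v)}\,N.$$
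Links of vertices are proper subsets of $V$. So if $C(v,x,1)=C$ for some $v$ and $x$, then $C^x\le D(\cU_0)\rtimes K$, as required.

Suppose that $C(v,x,1)\ne C$ for all $v$ and $x$. Since $C$ is finite and the products $\hA_{\lk v}\hA_{\lk k(v)}$ are closed, for each $x$ there is an open $N_x$ with $C(v,x,N_x)\neq C$ for all $v$. The group $C(v,x,N)$ depends on $x$ only through $xN$, and it decreases with $N$. Covering $\hA$ by finitely many cosets $xN_x$, we find one open $N$ such that $C(v,x,N)\ne C$ for all $v$ and $x$.

Let $X$ be the universal cover of the Salvetti complex of $A$. Put $H=N\cap A$ and $Y=H\backslash X$. Then $Y$ is a compact special cube complex with vertex set $\hA/N$. Its hyperplanes are the pairs $M=(v,x\hA_{\lk v}N)$. Two of them cross exactly when their first entries are adjacent and their cosets intersect. The group $C$ acts on $Y$, and the generators of $C(v,x,N)$ are precisely the elements that send $M$ to $M$ or to a hyperplane crossing $M$.

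Let $\Delta$ be the crossing graph of $Y$. In the subgraph of $\Delta$ spanned by the orbit $CM$, the component of $M$ is $C(v,x,N)M$. Since $C(v,x,N)$ is a proper subgroup of $C$ containing the stabilizer of $M$, this component is not the whole orbit. So every $C$-orbit of vertices of $\Delta$ spans a disconnected subgraph.

The group $G=NC\cap(A\rtimes K)$ has finite index in $A\rtimes K$. Its completion is $NC$, and $G/H\cong C$. It acts properly and cocompactly on $X$, preserving the natural orientation of the edges. By Proposition \ref{embedding}, $G$ is a virtual retract of $A_\Delta\rtimes C$, and the subgroup $C\le\hG$ becomes a complement in $\hA_\Delta\rtimes C$. Proposition \ref{disconnected} and Lemma \ref{retract} now show that $C$ is conjugate into $G\le A\rtimes K$.
\end{proof}

We turn to the descent. Let $\cU$ be a nonempty family, and let $U_1,\dots,U_m$ be the distinct members of the $K$-orbit of a maximal member of $\cU$. Then $\cU'=\cU\setminus\{U_1,\dots,U_m\}$ is a family. Put
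$$D=D(\cU),\qquad E=D(\cU'),\qquad B_i=\hA_{U_i},\qquad B_i'=E\cap B_i.$$
Note that $B_i'$ contains $A_{U_i}$ and every $\hA_W$ with $W\subsetneq U_i$. Since $E$ is preserved by the retractions, $E_{\st U_i}=B_i'\times E_{\lk U_i}$.

\begin{lem}\label{presentation}
The group $D$ is the quotient of the abstract free product $E\ast B_1\ast\dots\ast B_m$ by the following relations:
\begin{itemize}
\item[(R1)] the copies of $B_i'$ in $E$ and in $B_i$ are identified;
\item[(R2)] $B_i$ commutes with $E_{\lk U_i}$;
\item[(R3)] $B_i$ commutes with $B_j$ whenever $U_j\subseteq\lk U_i$.
\end{itemize}
\end{lem}

\begin{proof}
Let $P$ be this quotient. It maps onto $D$. Call the letters of a word that are taken from the $B_i$ its \emph{syllables}. We show by induction on the number $n$ of syllables that a word $w$ which is trivial in $\hA$ is trivial in $P$. This is clear for $n=0$.

For $n>0$ we may assume after conjugation that $w=b_1e_1\cdots b_ne_n$, with $b_t\in B_{i_t}$ and $e_t\in E$. If some $b_t$ lies in $B'_{i_t}$, then (R1) lowers $n$. So suppose that none does, and put $i=i_1$ and $U=U_i$.

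Write each $e_t$ as a product of elements of $A$ and of groups $\hA_W$ with $W\in\cU'$, and apply Lemma \ref{cancel}. By maximality, the only member of $\cU$ containing $U$ is $U$ itself, and $U\notin\cU'$. Hence there is $t>1$ with $i_t=i$ such that
$$w=b_1\,y\,b_t\,z,$$
where the subword $y$ represents an element of $\hA_{\st U}$. Then so does $z$. Together $y$ and $z$ have $n-2$ syllables. After a cyclic permutation we may therefore assume that $y$ has $s\le(n-2)/2$ syllables.

Apply $r_{\st U}$ to each letter of $y$. A letter from $E$ goes into $B_i'\times E_{\lk U}$. A syllable from $B_j$ with $U_j\not\subseteq\st U$ goes into the same group, since $U_j\cap\st U$ is a proper subset of $U_j$. If $U_j\subseteq\st U$, the syllable is unchanged; in this case irreducibility and maximality give $j=i$ or $U_j\subseteq\lk U$.

We obtain a word $y'$ with at most $s$ syllables that equals $y$ in $\hA$. Since $2s<n$, induction gives $y=y'$ in $P$. By (R1)--(R3) we can write $y'=bl$ in $P$, where $b\in B_i$ and $l$ is a word with at most $s$ syllables that commutes with $B_i$. Thus $w=(b_1bb_t)\,l\,z$ in $P$, and this word has fewer than $n$ syllables.
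\end{proof}

The cube complex in the next proof is modelled on Davis's realization of a right-angled building \cite{Da}.

\begin{pro}\label{descent}
Every complement $C\le D\rtimes K$ is conjugate either into $E\rtimes K$, or into $\hA_W\rtimes K$ for some $K$-invariant subset $W\subseteq\st U_1$.
\end{pro}

\begin{proof}
Call $I\subseteq\{1,\dots,m\}$ \emph{commuting} if $U_j\subseteq\lk U_i$ for all distinct $i,j\in I$. Put $L(I)=\bigcap_{i\in I}\lk U_i$, with $L(\emptyset)=V$.

For commuting sets $I\subseteq J$, let $[I,J]$ be the face of $[0,1]^m$ on which the coordinates in $I$ equal $1$ and those outside $J$ equal $0$. The union $F$ of these faces is star-shaped about the origin, and hence contractible. To the face $[I,J]$ we attach the subgroup
$$D_{I,J}=\prod_{i\in I}B_i\times\prod_{j\in J\setminus I}B_j'\times E_{L(J)}$$
of $D$. If $[I',J']$ is a face of $[I,J]$, that is, if $I\subseteq I'\subseteq J'\subseteq J$, then $D_{I,J}\le D_{I',J'}$. So these subgroups form a simple complex of groups over $F$.

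Let $\mathcal X$ be its development. This is the cube complex obtained from $D\times F$ by identifying $(g,p)$ with $(g',p)$ whenever $g^{-1}g'\in D_{I,J}$, where $[I,J]$ is the smallest face containing $p$. We claim that $\mathcal X$ is CAT(0).

The direct limit of the groups $D_{I,J}$ is generated by the images of $E=D_{\emptyset,\emptyset}$ and of the groups $B_i\le D_{\{i\},\{i\}}$. The relations (R1)--(R3) hold in it. By Lemma \ref{presentation}, its natural map to $D$ is an isomorphism. Since $F$ is simply connected, $\mathcal X$ is connected and simply connected \cite[Proposition II.12.20]{BH}.

Up to the action of $D$, every vertex of $\mathcal X$ is of the form $[I,I]$. Its stabilizer is $D_{I,I}=\prod_{i\in I}B_i\times E_{L(I)}$. The cubes containing it are the $g[I',J]$ with $I'\subseteq I\subseteq J$ and $g\in D_{I,I}/D_{I',J}$. For each $j\notin I$ such that $I\cup\{j\}$ is commuting, put $W_j=L(I)\cap\st U_j$. Then
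$$D_{I',J}=\prod_{i\in I'}B_i\times\prod_{i\in I\setminus I'}B_i'\times\bigcap_{j\in J\setminus I}E_{W_j},$$
where an empty intersection means $E_{L(I)}$. Therefore the link of the vertex is the join of the discrete sets $B_i/B_i'$, $i\in I$, with the following simplicial complex. Its vertices are the pairs $(j,gE_{W_j})$ with $g\in E_{L(I)}$. A set of them spans a simplex when the indices are distinct and form a commuting set, and the cosets have a common element. By Lemma \ref{helly}(i) this complex is flag. So all links are flag, and the claim follows from Gromov's criterion. Being finite dimensional, $\mathcal X$ is also complete.

The group $K$ permutes the $U_i$, and hence the coordinates of $F$, compatibly with its action on the groups $D_{I,J}$. So $D\rtimes K$ acts on $\mathcal X$. The finite group $C$ fixes a point \cite[Corollary II.2.8]{BH}. It therefore preserves a cube $g[I,J]$, and it fixes the vertex $g[I,I]$, which is the unique vertex of that cube with fewest coordinates equal to $1$.

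Thus $I$ is $K$-invariant and $C^g\le D_{I,I}\rtimes K$. If $I=\emptyset$, then $D_{I,I}=E$. Otherwise $I=\{1,\dots,m\}$ and $D_{I,I}\le\hA_W$, where $W=U_1\cup\dots\cup U_m\cup L(I)$ is $K$-invariant and contained in $\st U_1$.
\end{proof}

\begin{thm}\label{raag}
Let $K$ be a finite group acting on a finite graph $\Gamma$. Then $A_\Gamma\rtimes K$ has no new finite subgroups.
\end{thm}

\begin{proof}
A finite subgroup $F\le\hA\rtimes K$ acts on $\Gamma$ through $K$, and it is the image of a complement under the natural map $\hA\rtimes F\to\hA\rtimes K$. So it suffices to show that every complement $C$ preserves a left coset of $A$ in $\hA$. We use induction on $|V|$, for all $K$ at once, starting from $V=\emptyset$.

Suppose first that $V$ has irreducible factors $V_1,\dots,V_r$ with $r\ge2$. Then $\hA=\prod_j\hA_{V_j}$, and the action of $C$ permutes the coordinates. The stabilizer of $V_j$ in $C$ acts on $\hA_{V_j}$ as a complement for the graph spanned by $V_j$. By induction it preserves a coset of $A_{V_j}$. Choose such a coset for one $j$ in each orbit, and transport it by $C$ to the other members of the orbit. The product of the resulting cosets is a $C$-invariant coset of $A$.

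Suppose now that $V$ is irreducible. By Proposition \ref{top} there is a family $\cU$ such that $C$ is conjugate into $D(\cU)\rtimes K$. Choose $\cU$ minimal. If $\cU=\emptyset$ we are done. Otherwise, Proposition \ref{descent} and minimality show that $C$ is conjugate into $\hA_W\rtimes K$ with $W\subseteq\st U_1$. Since $V$ is irreducible and $U_1\ne V$, we have $\st U_1\ne V$. By induction $C$ is conjugate into $A_W\rtimes K$.
\end{proof}

\section{Cubulated and relatively hyperbolic groups}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G$, $H$ and $X$ be as in the definition. Specialness passes to finite covers and to the cubical subdivision. So we may replace $H$ by its normal core and $X$ by its subdivision. Every edge now joins the centre of a cube of the original complex to the centre of one of its faces of codimension one. Orienting it towards the former gives a $G$-invariant orientation in which parallel edges agree. By Proposition \ref{embedding}, $G$ is a virtual retract of a group $A_\Gamma\rtimes Q$. The result follows from Theorem \ref{raag} and Lemma \ref{retract}.
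\end{proof}

In a hyperbolic virtually compact special group, finite subgroups that are conjugate in the completion are already conjugate in the group \cite[Section 6]{BZ}. Together with Theorem \ref{main} this gives the following.

\begin{cor}
Let $G$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex. Then $G\to\hG$ induces an isomorphism between the posets of conjugacy classes of finite subgroups.
\end{cor}

Theorem \ref{main} also says that fixed points can be detected in finite coverings.

\begin{cor}
A finite group $K$ of automorphisms of a compact connected special cube complex $Y$ fixes a point if and only if its action lifts to every finite characteristic covering of $Y$.
\end{cor}

\begin{proof}
Let $G$ be the group of all lifts of elements of $K$ to the universal cover $X$. It is virtually special cubulated. As $X$ is CAT(0), the group $K$ fixes a point of $Y$ if and only if $G\to K$ splits. By Theorem \ref{main} this happens if and only if $\hG\to K$ splits. By compactness, the latter means that $G/N\to K$ splits for every characteristic subgroup $N$ of finite index in $\pi_1Y$.
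\end{proof}

We come to relatively hyperbolic groups. Let $G$ be virtually compact special and hyperbolic relative to virtually abelian subgroups $P_1,\dots,P_n$. Given normal subgroups $N_i$ of finite index in $P_i$, let $G^*$ be the quotient of $G$ by the normal closure of all the $N_i$. We use two known facts.
\begin{itemize}
\item[(F1)] There are subgroups $P_i^0$ of finite index in $P_i$ such that $G^*$ is hyperbolic and virtually compact special whenever $N_i\le P_i^0$ for all $i$ (\cite[Theorem 15.6]{Wi}; see also \cite{Ei}).
\item[(F2)] There are a finite set $Z\subseteq G\setminus\{1\}$ and finitely many finite subgroups $F_1,\dots,F_l$ of $G$ with the following property. If all the $N_i$ avoid $Z$, then each $P_i/N_i$ embeds in $G^*$ \cite{Os}, and every finite subgroup of $G^*$ is conjugate into the image of some $P_i$ or some $F_j$ (\cite[Section 4]{GM}; see also \cite{DG}).
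\end{itemize}

\begin{proof}[Proof of Theorem \ref{relhyp}]
Let $F\le\hG$ be finite, and let $N$ be a normal subgroup of finite index in $G$. Since $G$ is residually finite, we can choose subgroups $N_i\le N$ to which (F1) and (F2) apply. Then $G\to G/N$ factors through $G^*$. By Theorem \ref{main}, the image of $F$ in the completion of $G^*$ is conjugate into $G^*$. So the image of $F$ in $G/N$ is conjugate into the image of one of $P_1,\dots,P_n,F_1,\dots,F_l$.

This list is finite, so one member of it works for all $N$. By compactness $F$ is conjugate into the closure of that member. If the member is some $F_j$, we are done.

Suppose it is $P=P_i$. Arbitrarily deep finite quotients of $P$ embed in the residually finite groups $G^*$, so the closure of $P$ is $\widehat P$, and we may assume that $F\le\widehat P$. Let $\Z^d$ be a normal subgroup of finite index in $P$. Then $\widehat P/P=\widehat\Z^d/\Z^d$ is a rational vector space, on which $\widehat P$ acts by affine maps. The group $F$ fixes the barycentre $\gamma P$ of any of its orbits, and so $F^\gamma\le P$.
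\end{proof}

It remains to give the example. Recall that a group $G$ is \emph{good} if $H^q(\hG,M)\to H^q(G,M)$ is bijective for all $q$ and all finite modules $M$. Goodness is a commensurability invariant \cite{GJZ}, and right-angled Artin groups are good (see \cite{MZ}). The group we use is one of those constructed by Leary and Nucinkis \cite{LN}.

\begin{proof}[Proof of Theorem \ref{example}]
The group $K=\mathrm{Alt}(5)$ acts simplicially and without a fixed point on a finite contractible complex \cite{FR}. Let $\Gamma$ be the $1$-skeleton of its barycentric subdivision. Each $K$-orbit of vertices has at least two elements and spans no edge.

Let $\varphi:A\to\Z$ send every vertex to $1$, and put $B=\ker\varphi$. Then $B$ has a finite classifying space \cite{BB}, so $G=B\rtimes K$ is residually finite and of type $VF$. Write $A=B\rtimes\langle t\rangle$. Since $B$ is finitely generated, $\hA=\widehat B\rtimes\widehat\Z$. Thus $\widehat B=\ker\widehat\varphi$ and $\hG=\widehat B\rtimes K$.

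We first check that $B$, and hence $G$, is good. A finite $B$-module $M$ extends to $A(n)=B\rtimes\langle t^n\rangle$ for all multiples $n$ of some $n_0$. Ordering these by divisibility, we have
$$H^q(\widehat B,M)=\varinjlim H^q(\widehat{A(n)},M)=\varinjlim H^q(A(n),M).$$
There are exact sequences
$$0\to H^1(n\Z,H^{q-1}(B,M))\to H^q(A(n),M)\to H^q(B,M)^{n\Z}\to0.$$
The cohomology groups of $B$ with coefficients in $M$ are finite. So the terms on the left have direct limit $0$, and those on the right have direct limit $H^q(B,M)$, as required.

Next, let $z\in\hA$ be fixed by $K$, and let $O$ be an orbit of vertices. Apply (\ref{amalgam}) to the graph spanned by $O$, so that the first factor is $K$ and the amalgamated subgroup is a proper subgroup of $K$. The element $r_O(z)$ centralizes $K$, so it is trivial by (Z2). Hence $\widehat\varphi(z)=\sum_O\widehat\varphi(r_O(z))=0$.

For every $x\in\hA$ the subgroup $K^x$ lies in $\hG$, because $\widehat\varphi(x^{-1}k(x))=0$. Suppose that $K^x$ and $K^y$ are conjugate in $\hG=K^x\widehat B$. Then $K^{xb}=K^y$ for some $b\in\widehat B$. The element $xby^{-1}\in\hA$ normalizes $K$, so it is fixed by $K$, and therefore $\widehat\varphi(x)=\widehat\varphi(y)$. As $\widehat\Z$ is uncountable, the subgroups $K^x$ fall into uncountably many conjugacy classes in $\hG$.
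\end{proof}

\end{document}
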